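\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\ve}{\varepsilon}
\newcommand{\Bad}{\operatorname{Bad}}

\title{Cassels' problem --- a logarithmic barrier for every lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine a limit to logarithmic improvements in the inhomogeneous Littlewood problem that applies to every pair of real numbers: for a set of shifts of full dimension, no more than one logarithm can be gained, up to a power of the double logarithm. More generally, every lattice in $\RR^d$ has a full-dimensional set of translates on which the product of the coordinates is at least $(\log\|v\|)^{-(d-2)-o(1)}$. No Diophantine condition is needed. Lattices from totally real number fields show that the exponent $d-2$ in this statement is best possible.
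\end{abstract}

\maketitle

\section{Introduction}

For a real number $u$, write $\langle u\rangle$ for its distance to $\ZZ$. Littlewood conjectured that $\liminf_{q\to\infty}q\langle qu\rangle\langle qv\rangle=0$ for all $u,v\in\RR$. Cassels \cite[p.~307]{C} asked whether at least one pair $(u,v)$ satisfies
\begin{equation}\label{eq:cassels}
\liminf_{|q|\to\infty}|q|\langle qu-\alpha\rangle\langle qv-\beta\rangle=0
\qquad\text{for all }\alpha,\beta\in\RR.
\end{equation}
Shapira \cite{S} proved that almost every pair does. The property fails when $1,u,v$ are rationally dependent \cite{S}, and also for some independent pairs of Liouville numbers, as Moshchevitin \cite{M2} has recently shown.

Gorodnik and Vishe \cite{GV} gave the first rate in \eqref{eq:cassels}. Let $\log_{(s)}$ be the $s$-fold iterate of $x\mapsto\max(1,\log x)$. They proved that for almost every pair one can insert the factor $(\log_{(5)}|q|)^\delta$ with some $\delta>0$. Beresnevich, Ram\'irez and Velani \cite[Conjecture~6.2]{BRV} conjectured that for almost every pair the lower limit stays finite even with the factor $\log q$. For results on that scale with one of the two shifts held fixed, see \cite{CT,HSSZ}.

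Since Cassels asked for a single pair, the quantitative form of his question is how large a factor the \emph{best} pair allows. In the homogeneous problem there is no limit, because Liouville numbers allow any factor. In the inhomogeneous problem the Borel--Cantelli lemma, applied to the shifts, rules out $(\log q)^{2+\epsilon}$. We know of no smaller exponent in the literature that is valid for all pairs. Our first theorem lowers the exponent to $1$. Thus no pair, however special, has a better exponent than the one conjectured for typical pairs.

\begin{thm}\label{th:pairs}
There is an absolute constant $c>0$ such that for every $(u,v)\in\RR^2$, the set of $(\alpha,\beta)\in\RR^2$ satisfying
$$
(\log_{(1)}|q|)\,(\log_{(2)}|q|)^8\,|q|\langle qu-\alpha\rangle\langle qv-\beta\rangle\ge c
\qquad\text{for all }q\in\ZZ\setminus\{0\}
$$
has Hausdorff dimension $2$.
\end{thm}

The closest earlier work constructs pairs that are multiplicatively badly approximable. Using the method of Peres and Schlag \cite{PS}, Bugeaud and Moshchevitin \cite{BM} obtained such pairs with the factor $(\log q)^2$, and Moshchevitin \cite{M1} gave inhomogeneous variants. Badziahin \cite{B}, building on \cite{BV}, reached $\log q\log\log q$ in the homogeneous problem. In these constructions $u$ satisfies a Diophantine condition and $v$ is chosen. In Theorem~\ref{th:pairs} both numbers are prescribed and arbitrary.

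\medskip

As in \cite{S,GV}, the problem extends to \emph{grids}, that is, to translates $\Delta+w$ of a lattice $\Delta\subset\RR^d$. For $v\in\RR^d$ put $N(v):=v_1\cdots v_d$, and let $\|v\|$ be the maximum norm.

\begin{defn}
Let $h:[0,\infty)\to[1,\infty)$. A grid $\Lambda$ is \emph{$h$-multiplicatively bad} if $\inf_{v\in\Lambda}h(\|v\|)|N(v)|>0$. We write $\Bad(\Delta,h)$ for the set of $w\in\RR^d$ such that $\Delta+w$ has this property.
\end{defn}

For $d=2$, Davenport \cite{D} proved that $\Bad(\Delta,1)$ is non-empty for the lattice of any indefinite binary quadratic form that does not represent zero. This underlies his proof that only finitely many real quadratic fields are norm-Euclidean. For $d\ge3$ the analogous statement fails for almost every lattice \cite{S}. The next theorem restores it with a logarithmic correction.

\begin{thm}\label{th:lattices}
Let $d\ge3$ and $h_d(x):=(\log_{(1)}x)^{d-2}(\log_{(2)}x)^{2d+2}$.
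\begin{enumerate}
\item[(i)] For every compact set $\cK$ of lattices in $\RR^d$ there is $c>0$ such that, for every $\Delta\in\cK$, the set of $w\in[0,1]^d$ with
$$
h_d(\|v\|)\,|N(v)|\ge c\qquad\text{for all }v\in\Delta+w
$$
has Hausdorff dimension $d$.
\item[(ii)] For any lattices $\Delta_1,\Delta_2,\dots$ in $\RR^d$, the set $\bigcap_j\Bad(\Delta_j,h_d)$ has Hausdorff dimension $d$ in every non-empty open set.
\end{enumerate}
\end{thm}

Part (i) gives the analogue of Theorem~\ref{th:pairs} for every real $m\times n$ matrix, with exponent $m+n-2$; see \eqref{eq:matrix}. The Borel--Cantelli lemma would need an exponent larger than $d-1$ in Theorem~\ref{th:lattices}. The exponent $d-2$ cannot be lowered:

\begin{thm}\label{th:sharp}
Let $\Delta\subset\RR^d$ be the image of a full module in a totally real number field of degree $d\ge3$ under the real embeddings. If $h(x)=(\log_{(1)}x)^\lambda$ with $0\le\lambda<d-2$, then $\Bad(\Delta,h)$ has Hausdorff dimension strictly less than $d$.
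\end{thm}

For these lattices, which are the subject of Wang's effective density theorem \cite{W}, the critical exponent for full dimension is therefore exactly $d-2$.

Two things are not achieved here. We do not remove the power of the double logarithm, and we do not claim that it is necessary. Also, Theorem~\ref{th:sharp} proves optimality in the sense of dimension. It does not show that the set of bad shifts is empty below the critical exponent, and we do not prove the conjecture of \cite{BRV}.

\medskip

The shift $w$ is constructed block by block from its binary digits. At the $n$-th digit about $n^{d-2}$ thin boxes have to be avoided. If the diagonal orbit of $\Delta$ is bounded, the chance of hitting such a box depends only on $O(\log n)$ recent digits, as in \cite{PS}. For a general lattice this is false: after a long excursion to the cusp, digits chosen much earlier can make many boxes dangerous at once. Two geometric facts overcome this. Each box that matters is sensitive to at most $2d$ blocks of digits. Moreover, the boxes that are sensitive to digits $R$ places back have density $O((\log n)/R)$.

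Section~\ref{sec:prelim} translates the problem into the avoidance of boxes. Section~\ref{sec:cusp} proves the two geometric facts. Section~\ref{sec:compact} treats number fields, using Baker's theorem. The three theorems are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and boxes}
We write $e(t):=\exp(2\pi it)$ and $\lg x:=\max(1,\log_2x)$. The dual lattice of $\Delta$ is $\Delta^*:=\{\xi:\xi\cdot\Delta\subset\ZZ\}$. For $\xi\in\RR^d$ and $\tau\in\ZZ^d$ put
$$
m(\xi):=\max(2,\lceil\log_2\|\xi\|\rceil),\qquad
\|\xi\|_\tau:=\max_i2^{-\tau_i}|\xi_i|,\qquad
\Pi_\tau:=\prod_{i=1}^d[-2^{-\tau_i},2^{-\tau_i}].
$$
Thus $|\xi\cdot v|\le d\|\xi\|_\tau$ for $v\in\Pi_\tau$.

We fix a compact set $\cK$ of lattices and a closed dyadic cube $Q_0\subset\RR^d$ of side $2^{-k_0}$, where $k_0\ge2$. The lattice $\Delta$ ranges over $\cK$. Implied constants may depend on $d$, $\cK$ and $Q_0$. Outside Section~\ref{sec:compact}, any further dependence is shown by a subscript or stated explicitly.

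\subsection{Dynamical reformulation}
Let $A$ be the group of positive diagonal matrices of determinant one. A grid misses $\Pi_\tau$ exactly when a certain point of its $A$-orbit misses a cube of the same volume centred at the origin. Given $\ve\in(0,1/2)$, define the nondecreasing function
$$
\ell(n):=\big\lceil\log_2\big(\ve^{-1}n^{d-2}(\lg n)^{2d+2}\big)\big\rceil\qquad(n\ge1),
$$
and put $\ell(n):=\ell(1)$ for $n\le0$. Let $n(\tau):=\max_i\tau_i$ and
$$
\cT:=\{\tau\in\ZZ^d:\ \tau_1+\dots+\tau_d=\ell(n(\tau))\}.
$$
If $\tau\in\cT$ and $n=n(\tau)$, then $n\ge1$ and $-dn\le\tau_i\le n$ for all $i$. So $\cT$ has $O(n^{d-2})$ elements with $n(\tau)=n$, uniformly in $\ve$.

\begin{lem}\label{l:boxes}
If a grid $\Lambda$ misses $\Pi_\tau$ for every $\tau\in\cT$, then $h_d(\|v\|)|N(v)|\gg_\ve1$ for all $v\in\Lambda$.
\end{lem}

\begin{proof}
Let $v\in\Lambda$ and $m=m(v)$. Start from $\tau=(-m,\dots,-m)$, so that $v\in\Pi_\tau$. Repeatedly increase some coordinate of $\tau$ by $1$, as long as this can be done keeping $v\in\Pi_\tau$. The integer $\sum_i\tau_i-\ell(n(\tau))$ is negative at the start and grows by at most $1$ at each step. By hypothesis it never vanishes, so it stays negative. Hence $n(\tau)-(d-1)m<\ell(n(\tau))$, which gives $n(\tau)\le O_\ve(m)$. The process therefore stops. At that moment $|v_i|>2^{-\tau_i-1}$ for every $i$, and
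$$
|N(v)|>2^{-d-\ell(n(\tau))}\gg_\ve m^{-(d-2)}(\lg m)^{-2d-2}.\qedhere
$$
\end{proof}

\subsection{Trigonometric majorants}
Fix a Schwartz function $\phi\ge0$ on $\RR$ such that $\phi\ge1$ on $[-1,1]$ and $\hat\phi$ is supported in $[-1,1]$. For $\tau\in\cT$ let
$$
f_\tau(w):=\sum_{v\in\Delta+w}\ \prod_{i=1}^d\phi(2^{\tau_i}v_i).
$$
If $f_\tau(w)<1$, then $\Delta+w$ misses $\Pi_\tau$. By Poisson summation, $f_\tau$ is a trigonometric polynomial with coefficients $O(2^{-\ell(n(\tau))})$ and with frequencies in
$$
\Sigma_\tau:=\{\xi\in\Delta^*:\|\xi\|_\tau\le1\}.
$$

\section{Excursions to the cusp}\label{sec:cusp}

The aim of this section is to describe the sizes of the frequencies in $\Sigma_\tau$. We first dispose of the positions $\tau$ that lie deep in the cusp. As in the transference arguments of Khintchine \cite{K}, each of them is controlled by one dual vector. The point is that few dual vectors suffice.

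The \emph{type} of $\xi\in\RR^d$ is the vector $(\lceil\log_2|\xi_i|\rceil)_{i\le d}\in(\ZZ\cup\{-\infty\})^d$. It determines $m(\xi)$. Choose a set $\Xi\subset\Delta^*\setminus\{0\}$ containing exactly one vector of each type that occurs in $\Delta^*\setminus\{0\}$.

\begin{lem}\label{l:types}
The number of $\xi\in\Xi$ with $m(\xi)\le m$ is $O(m^d)$.
\end{lem}

\begin{proof}
Let $S$ be the set of non-zero $\xi\in\Delta^*$ with $\|\xi\|\le2^m$. In a suitable basis of $\Delta^*$, its elements have integer coordinates of size at most $X\ll2^m$. Fix $i$. Choose $\zeta^{(1)},\zeta^{(2)},\dots\in S$ successively, each minimising $|\zeta^{(j)}_i|$ among the elements of $S$ outside the span of the previous ones.

Given $\xi\in S$, let $j$ be minimal such that $\xi$ lies in the span of $\zeta^{(1)},\dots,\zeta^{(j)}$. By Cramer's rule, its coefficients are at most $d!X^d$ in absolute value. Hence
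$$
|\zeta^{(j)}_i|\le|\xi_i|\le d\cdot d!X^d|\zeta^{(j)}_i|.
$$
So the $i$-th entry of the type takes $O(m)$ values on $S$.
\end{proof}

Put $\nu:=2d(d+2)+1$, and let $M\ge3$ be an integer parameter. We call $\tau\in\ZZ^d$ \emph{cuspidal} if $\|\xi\|_\tau<m(\xi)^{-\nu}$ for some $\xi\in\Delta^*$ with $m(\xi)\ge M$. If $\tau$ is not cuspidal, then
\begin{equation}\label{eq:noncusp}
\|\xi\|_\tau\gg_M m(\xi)^{-\nu}\qquad\text{for all }\xi\in\Delta^*\setminus\{0\}.
\end{equation}
Indeed, when $m(\xi)<M$ we apply the definition to the multiple $2^j\xi$ with $m(2^j\xi)=M$.

For $\xi\in\Xi$ with $m(\xi)\ge M$, put $\omega_\xi:=2d\,m(\xi)^{-\nu}$ and
\begin{equation}\label{eq:fxi}
g_\xi(w):=\sum_{p\in\ZZ}\phi\Big(\frac{\xi\cdot w+p}{\omega_\xi}\Big)
=\omega_\xi\sum_{|p|\le1/\omega_\xi}\hat\phi(\omega_\xi p)\,e(p\,\xi\cdot w).
\end{equation}

\begin{lem}\label{l:slab}
If $g_\xi(w)<1$ for all $\xi\in\Xi$ with $m(\xi)\ge M$, then $\Delta+w$ misses $\Pi_\tau$ for every cuspidal $\tau$.
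\end{lem}

\begin{proof}
Replace the vector in the definition of a cuspidal position by the vector $\xi\in\Xi$ of the same type. Then $\|\xi\|_\tau<2m(\xi)^{-\nu}$. A point $v\in(\Delta+w)\cap\Pi_\tau$ would give $\langle\xi\cdot w\rangle\le|\xi\cdot v|<\omega_\xi$, and hence $g_\xi(w)\ge1$.
\end{proof}

At the remaining positions the frequencies fall into at most $d$ narrow ranges of size.

\begin{defn}
A finite set $\Sigma\subset\RR^d$ is \emph{$C$-clustered} if
\begin{enumerate}
\item[(i)] for every $m\ge2$, it has at most $Cm^{\nu d}$ elements with $m(\xi)\le m$;
\item[(ii)] the numbers $m(\xi)$, $\xi\in\Sigma\setminus\{0\}$, are covered by at most $d$ intervals of the form $[m-\nu d\log_2m-C,\,m]$ with $m\ge2$.
\end{enumerate}
\end{defn}

By \eqref{eq:fxi}, the frequencies of $g_\xi$ form a $3$-clustered set.

\begin{lem}\label{l:cluster}
If $\tau$ is not cuspidal, then $\Sigma_\tau$ is $C$-clustered with $C=O_M(1)$.
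\end{lem}

\begin{proof}
By \eqref{eq:noncusp}, distinct dual vectors of norm at most $2^m$ are at distance $\gg_Mm^{-\nu}$ in the norm $\|\cdot\|_\tau$. Therefore
\begin{equation}\label{eq:count}
\#\{\xi\in\Delta^*:\ m(\xi)\le m,\ \|\xi\|_\tau\le d\}\ll_Mm^{\nu d}.
\end{equation}
This proves (i).

Choose $\zeta^{(1)},\zeta^{(2)},\dots\in\Sigma_\tau$ successively, each minimising $\|\cdot\|$ outside the span of the previous ones. Attach a non-zero $\xi\in\Sigma_\tau$ to the least $j$ such that $\xi$ lies in the span of $\zeta^{(1)},\dots,\zeta^{(j)}$. Then $\|\xi\|\ge\|\zeta^{(j)}\|$. Let
$$
P:=\big\lfloor\|\xi\|/(2d\|\zeta^{(j)}\|)\big\rfloor .
$$
For $1\le p\le P$, expand $p\xi/P$ in the basis $\zeta^{(1)},\dots,\zeta^{(j)}$ and round the coefficients to nearest integers. This moves the point by at most $d\|\zeta^{(j)}\|/2$ in $\|\cdot\|$ and by at most $d/2$ in $\|\cdot\|_\tau$. We obtain $P$ distinct dual vectors with $\|\cdot\|\le2\|\xi\|$ and $\|\cdot\|_\tau\le d$. By \eqref{eq:count}, $P\ll_Mm(\xi)^{\nu d}$, so that
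$$
0\le m(\xi)-m(\zeta^{(j)})\le\nu d\log_2m(\xi)+O_M(1).
$$
Applying this to the longest vector attached to each $j$ gives (ii).
\end{proof}

The clusters can be far apart. To measure this, define the \emph{lag} of $\tau\in\cT$ by
$$
R(\tau):=\max\big(\{0\}\cup\{n(\tau)-m(\xi):\ \xi\in\Sigma_\tau\setminus\{0\}\}\big).
$$
A non-cuspidal position with a large lag lies near the edge of a large cuspidal region. Such positions are therefore sparse.

\begin{prop}\label{p:sparse}
Let $T,R\ge1$, and let $J\subset[T/2,T]$ be an interval. The number of non-cuspidal $\tau\in\cT$ with $n(\tau)\in J$ and $R(\tau)\ge R$ is
$$
\ll_M\Big(1+\frac{|J|}{R}\Big)T^{d-2}\lg T,
$$
uniformly in $\ve$.
\end{prop}

\begin{proof}
By symmetry it suffices to count the positions with $\tau_1=n(\tau)$. Let $z:=(1-d,1,\dots,1)$. A line $\tau+\ZZ z$ is determined by $\sum_i\tau_i$ and the differences $\tau_i-\tau_2$, $3\le i\le d$. The function $\ell$ takes $O(1)$ values on $J$. Hence the positions being counted lie on $O(T^{d-2})$ such lines. On each line they lie among at most $|J|+1$ consecutive points.

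Let $\tau$ be one of these positions. There is a non-zero $\xi\in\Sigma_\tau$ with $m(\xi)\le\tau_1-R$. For integers $0\le y\le R/d$ we have
$$
\|\xi\|_{\tau+yz}\le\max\big(2^{-R+(d-1)y},\,2^{-y}\big)=2^{-y}.
$$
Since $m(\xi)\le T$, it follows from \eqref{eq:noncusp} that $\tau+yz$ is cuspidal unless $y\ll_M\lg T$. Applying this to the first counted position in a run of $\lfloor R/d\rfloor+1$ consecutive points of a line, we see that the run contains $O_M(\lg T)$ counted positions. On each line $O(1+|J|/R)$ runs suffice.
\end{proof}

\section{Compact $A$-orbits}\label{sec:compact}

Let $\KK$ be a totally real field of degree $d\ge3$, viewed inside $\RR^d$ through its embeddings, so that multiplication is coordinatewise. Let $\Delta\subset\KK$ be a full module. Then $\Delta^*\subset\KK$ is its dual for the trace form. The totally positive units preserving $\Delta$ form a group $B$. By Dirichlet's unit theorem, $B$ is a lattice in $A$. Fix $0<\lambda'<d-2$. In this section constants may depend on $\Delta$ and $\lambda'$.

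For a large constant $C_0$, the set
$$
B_n:=\{b\in B:\ 2^n\le b_1\le C_02^n,\ \ b_2,\dots,b_d\le1\}
$$
has cardinality $\asymp n^{d-2}$ for all large $n$. Put $\rho:=n^{-\lambda'/d}$, and let $\Omega_n$ be the set of $w\in\RR^d$ such that no grid $\Delta+bw$, $b\in B_n$, has a point of norm at most $\rho$. We show that $\Omega_n$ is thin in every small cube. Our argument is a second moment estimate combined with Baker's theorem. Both tools are standard in the effective theory of these actions; compare \cite{BLMV,W}.

\begin{prop}\label{p:thin}
There exist $\theta>0$ and $D\in\mathbb N$ with the following property. Let $n$ be large and $L:=D\lceil\log_2n\rceil$. In any dyadic cube of side $2^{-n+L}$, the proportion of dyadic subcubes of side $2^{-n-L}$ that meet $\Omega_n$ is at most $n^{-\theta}$.
\end{prop}

The proof rests on a bound for near coincidences between frequencies.

\begin{lem}\label{l:baker}
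Let $P_n:=\{\mu\in\Delta^*:0<\|\mu\|\le n\}$. For every $\eta>0$ there is an integer $D>d$ such that, for large $n$ and any $(b',\mu')\in B_n\times P_n$, at most $n^\eta$ pairs $(b,\mu)\in B_n\times P_n$ satisfy
\begin{equation}\label{eq:near}
|b_1\mu_1-b_1'\mu_1'|\le2^nn^{-D}.
\end{equation}
\end{lem}

\begin{proof}
Since $|N(\mu')|\gg1$, we have $|\mu'_1|\gg n^{1-d}$. So \eqref{eq:near} implies
\begin{equation}\label{eq:ratio}
b_1\mu_1=b'_1\mu'_1\big(1+O(n^{d-D})\big).
\end{equation}
We use Baker's theorem \cite[Theorem~3.1]{Ba} in the following form. If $\gamma_1,\dots,\gamma_r$ are multiplicatively independent positive algebraic numbers, then there is $D_0$ such that $|\sum_jp_j\log\gamma_j|\ge H^{-D_0}$ for all $H\ge2$ and all non-zero $p\in\ZZ^r$ with $\|p\|\le H$. Apply it to the first coordinates of a basis of $B$. Elements of $B_n$ have exponents $O(n)$ in this basis. Hence, if $D>d+D_0$, a solution $(b,\mu)$ of \eqref{eq:near} is determined by $\mu$.

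Let $Z$ be the number of solutions, and fix an integer $k\ge d/\eta$. Consider $k$-tuples of solutions $(b^{(j)},\mu^{(j)})$, $1\le j\le k$. The logarithm of $\prod_jb^{(j)}$ lies in a slab of thickness $O_k(1)$ and diameter $O_k(n)$. So this product takes $O_k(n^{d-2})$ values.

Suppose that two tuples give the same value, and let $\pi$ and $\tilde\pi$ be the corresponding products $\prod_j\mu^{(j)}$. By \eqref{eq:ratio}, $|\pi_1-\tilde\pi_1|\ll_kn^{k+d-D}$. Thus $|N(\pi-\tilde\pi)|\ll_kn^{kd+d-D}$. Now $\pi-\tilde\pi$ lies in a fractional ideal independent of $n$. If $D>kd+d$ and $n$ is large, we conclude that $\pi=\tilde\pi$.

Finally, a given $\pi$ has $n^{o(1)}$ representations as a product of $k$ elements of $P_n$. Indeed, take $q\in\mathbb N$ with $q\Delta^*\subset\mathcal O_{\KK}$. Each ideal $(q\mu^{(j)})$ divides $(q^k\pi)$, which has $n^{o(1)}$ ideal divisors. Each such divisor has $O((\log n)^{d-1})$ generators of maximum norm at most $qn$. Altogether $Z^k\le n^{d-2+o(1)}$, so $Z\le n^\eta$ for large $n$.
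\end{proof}

\begin{proof}[Proof of Proposition \ref{p:thin}]
For a large constant $C_1$, the function
$$
\Phi(x):=(1-x_1^2-\dots-x_d^2)\prod_i\phi(C_1x_i)
$$
has positive integral. It is non-positive for $\|x\|\ge1$, and $\hat\Phi$ has compact support. Put $\delta:=\rho^d=n^{-\lambda'}$. By Poisson summation,
$$
F(x):=\sum_{v\in\Delta+x}\Phi(v/\rho)=\sum_{\mu\in\Delta^*}c_\mu e(\mu\cdot x).
$$
Here $c_0\asymp\delta$ and $c_\mu\ll\delta$. Only $O(1/\delta)$ coefficients are non-zero, and for large $n$ they all have $\|\mu\|\le n$. The function
$$
S(w):=\sum_{b\in B_n}F(bw)=c_0|B_n|+\sum_{b\in B_n}\sum_{\mu\in P_n}c_\mu\,e(b\mu\cdot w)
$$
is non-positive on $\Omega_n$.

Put $\theta:=(d-2-\lambda')/3$, and take $D$ from Lemma~\ref{l:baker} with $\eta=\theta$. Let $Q$ be a cube with centre $x$ and side $t=2^{-n+L}$. Fix $w_2,\dots,w_d$, and integrate $|S-c_0|B_n||^2$ in $w_1$ against the weight $t^{-1}\phi((w_1-x_1)/t)$. Only pairs of frequencies satisfying \eqref{eq:near} contribute. So the mean of $|S-c_0|B_n||^2$ over $Q$ is
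$$
\ll\delta^2\cdot\delta^{-1}|B_n|\cdot n^\theta .
$$
By Chebyshev's inequality, $S\le c_0|B_n|/2$ holds on a proportion $\ll n^\theta/(\delta|B_n|)\ll n^{-2\theta}$ of $Q$.

The gradient of $S$ is $O(2^nn|B_n|)$. On a cube of side $2^{-n-L}$ the function $S$ thus varies by $O(n^{1-D}|B_n|)=o(\delta|B_n|)$. Consequently $S\le c_0|B_n|/2$ on the whole of any such cube that meets $\Omega_n$. The proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

By Lemmas~\ref{l:boxes} and \ref{l:slab}, to prove Theorem~\ref{th:lattices} we have to find many $w$ at which all functions in the family
$$
\cF(\Delta,M,\ve):=\{g_\xi:\ \xi\in\Xi,\ m(\xi)\ge M\}\cup\{f_\tau:\ \tau\in\cT\text{ not cuspidal}\}
$$
are less than $1$. Put $\nu_1:=\nu d+2$ and
$$
k_i:=k_{i-1}+8\nu_1\lceil\log_2k_{i-1}\rceil\qquad(i\ge1).
$$
We call $[k_{i-1},k_i]$ the \emph{$i$-th block}. The dyadic subcubes of $Q_0$ of side $2^{-k_i}$ form the \emph{$i$-th generation}. Let $E_i$ denote averaging over the cubes of this generation. For a continuous function $f\ge0$ and a finite set $I\subset\mathbb N$, put
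$$
W(f,I):=E_0f+\sum_{i\ge1,\ i\notin I}\|E_if-E_{i-1}f\|_\infty .
$$

\begin{defn}
A countable family of non-negative continuous functions on $Q_0$ has \emph{cost at most $\eta$} if the following data exist: for each $f$, a set $I(f)\subset\mathbb N$ with at most $2d$ elements; a partition of the family into classes $\mathcal C$; and numbers $K_{\mathcal C}\ge1$, such that
\begin{enumerate}
\item[(a)] $K_{\mathcal C}^{2d}\sum_{f\in\mathcal C}W(f,I(f))<1/2$ for every class $\mathcal C$;
\item[(b)] for every $i$, the sum of $1/K_{\mathcal C}$ over the classes containing some $f$ with $i\in I(f)$ is at most $\eta$.
\end{enumerate}
\end{defn}

Cost is countably subadditive. The main step is the following.

\begin{prop}\label{p:cost}
For every $\eta>0$ there are $M$ and $\ve$, depending only on $\eta$, $\cK$ and $Q_0$, such that $\cF(\Delta,M,\ve)$ has cost at most $\eta$ for all $\Delta\in\cK$.
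\end{prop}

We first convert clustering of frequencies into a bound for $W$.

\begin{lem}\label{l:blocks}
Let $f\ge0$ be a trigonometric polynomial with coefficients of modulus at most $\delta$ and with frequencies in a $C$-clustered set $\Sigma$. There is a set $I(f)$ of at most $2d$ indices such that $W(f,I(f))\ll_C\delta$. Each block with index in $I(f)$ is within distance $\nu_1\log_2m(\xi)$ of $m(\xi)$ for some non-zero $\xi\in\Sigma$.
\end{lem}

\begin{proof}
Write $e_\xi(w):=e(\xi\cdot w)$. We have $|E_ie_\xi|\le2^{k_i}/\|\xi\|$ and $|E_ie_\xi-e_\xi|\ll2^{-k_i}\|\xi\|$. Therefore
\begin{equation}\label{eq:increment}
\|E_ie_\xi-E_{i-1}e_\xi\|_\infty\ll2^{-\operatorname{dist}(m(\xi),[k_{i-1},k_i])}.
\end{equation}
Let $m_0\ge3$ be large in terms of $C$. Let $I(f)$ consist of the indices of the blocks lying within distance $\nu_1\log_2m(\xi)$ of $m(\xi)$ for some $\xi\in\Sigma$ with $m(\xi)\ge m_0$.

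Consider one of the intervals $[m-\nu d\log_2m-C,m]$ from the definition of a clustered set, with $m\ge m_0$. The blocks that it contributes to $I(f)$ all meet a single interval of length $4\nu_1\log_2m$ contained in $[m/2,2m]$. Each such block has length at least $8\nu_1\log_2(m/4)$, which exceeds $4\nu_1\log_2m$. So there are at most two of them, and $|I(f)|\le2d$.

By \eqref{eq:increment} and the bound for $E_0e_\xi$, a frequency with $m(\xi)\ge m_0$ contributes $O(\delta\,m(\xi)^{-\nu_1})$ to $W(f,I(f))$. Any other frequency contributes $O(\delta)$. Hence
$$
W(f,I(f))\ll\delta\Big(Cm_0^{\nu d}+\sum_{m\ge m_0}Cm^{\nu d-\nu_1}\Big)\ll_C\delta.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cost}]
We take the sets $I(f)$ from Lemma~\ref{l:blocks}. We choose first $M$ and then $\ve$.

\medskip
\noindent\underline{Step 1:} \emph{the functions $g_\xi$.}
Each $g_\xi$ forms its own class, with $K=m(\xi)^{d+2}$. Lemma~\ref{l:blocks} gives $W(g_\xi,I(g_\xi))\ll m(\xi)^{-\nu}$, with a constant independent of $M$. By the choice of $\nu$, the left side of (a) is $O(1/M)$. By Lemma~\ref{l:types}, the sum of $1/K$ over all these classes is also $O(1/M)$. We fix $M$ so large that the $g_\xi$ have cost at most $\eta/2$. From now on constants may depend on $M$, but not on $\ve$.

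\medskip
\noindent\underline{Step 2:} \emph{grouping the functions $f_\tau$.}
Let $\tau\in\cT$ be non-cuspidal, and write $n=n(\tau)$ and $R=R(\tau)\le n$. By Lemmas~\ref{l:cluster} and \ref{l:blocks},
\begin{equation}\label{eq:weight}
W(f_\tau,I(f_\tau))\ll\ve\,n^{-(d-2)}(\lg n)^{-2d-2}.
\end{equation}
Moreover, for some constant $C_2\ge2$, all blocks with index in $I(f_\tau)$ are contained in
$$
[\,n-R-C_2\lg n,\ n+C_2\lg n\,].
$$
Let $s$ be minimal with $2^s\ge R+2C_2\lg n$. Choose $p\in\ZZ$ such that this interval is contained in $J=[p2^s,(p+2)2^s]$, and put $f_\tau$ in a class $\mathcal C_J$. Set
$$
K_J:=K_0(s+1)^{1+1/(2d)}.
$$
For each $s$, a given block is contained in at most two of the intervals $J$. So the sum in (b) is $O(1/K_0)$. We fix $K_0\ge1$ so that it is at most $\eta/2$.

\medskip
\noindent\underline{Step 3:} \emph{the size of a class.}
Let $\mathcal C_J$ be non-empty, and let $T$ be the right endpoint of $J$. Every member has $n\in J$ and $2^s\ll n$. Hence $n\asymp T$ and $s+1\ll\lg T$. We claim that
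\begin{equation}\label{eq:class}
|\mathcal C_J|\ll T^{d-2}\lg T .
\end{equation}
If some member has $R\le2C_2\lg n$, then $|J|\ll\lg T$. In this case \eqref{eq:class} follows by counting all $\tau\in\cT$ with $n(\tau)\in J$. Otherwise every member has $R\ge2^{s-2}=|J|/8$. Then \eqref{eq:class} follows from Proposition~\ref{p:sparse}, applied to $O(1)$ dyadic ranges of $n$.

Combining \eqref{eq:weight} and \eqref{eq:class}, we obtain
$$
K_J^{2d}\sum_{f\in\mathcal C_J}W(f,I(f))\ll K_0^{2d}(s+1)^{2d+1}\,\ve\,(\lg T)^{-2d-1}\ll K_0^{2d}\ve .
$$
So (a) holds for all $J$ once $\ve$ is small enough.
\end{proof}

It remains to select the digits. A class is handled in at most $2d$ stages, and we allow its total mass to grow by the factor $K_{\mathcal C}$ at each stage.

\begin{lem}\label{l:select}
If a family $\cF$ has cost at most $1/(4d)$, then the set
$$
\{w\in Q_0:\ f(w)<1\text{ for all }f\in\cF\}
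$$
has Hausdorff dimension $d$.
\end{lem}

\begin{proof}
List $I(f)$ as $i_1(f)<i_2(f)<\cdots$, and put $i_0(f):=0$. For a class $\mathcal C$, $1\le j\le2d$ and $i\ge1$, let
$$
G_{\mathcal C,j,i}:=\sum_{f\in\mathcal C:\ i_j(f)=i}f .
$$
This function is non-negative, and it is integrable by (a). Starting from $Q_0$, we keep a cube of generation $i$ if its parent has been kept and if on this cube
\begin{equation}\label{eq:keep}
E_iG_{\mathcal C,j,i}\le K_{\mathcal C}\,E_{i-1}G_{\mathcal C,j,i}\qquad\text{for all }\mathcal C\text{ and }j.
\end{equation}
By Markov's inequality, each condition discards a proportion at most $1/K_{\mathcal C}$ of the children of a cube. It discards none unless $i\in I(f)$ for some $f\in\mathcal C$. By (b), at least half of the children of every kept cube are kept.

Distribute a unit mass by dividing it equally among the kept children at each step. A cube of generation $i$ receives mass at most $2^{i-d(k_i-k_0)}$. We have $i=o(k_i)$ and $k_{i+1}/k_i\to1$. By the mass distribution principle, the limit points of nested sequences of kept cubes form a set of dimension $d$.

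Fix such a sequence, with limit $w$, and evaluate all averages $E_if$ on its cubes. Fix a class $\mathcal C$, and write $K=K_{\mathcal C}$ and $W=\sum_{f\in\mathcal C}W(f,I(f))$. Summing over those $f\in\mathcal C$ for which $i_j(f)$ is defined, put
$$
Y_j:=\sum_fE_{i_j(f)}f\quad(j\ge0),\qquad
V_j:=\sum_f\ \sum_{i_{j-1}(f)<i<i_j(f)}\|E_if-E_{i-1}f\|_\infty\quad(j\ge1).
$$
Adding up \eqref{eq:keep} over $i$ gives
$$
Y_j\le K\sum_fE_{i_j(f)-1}f\le K(Y_{j-1}+V_j).
$$
Hence $Y_j\le K^j(Y_0+V_1+\dots+V_j)\le K^{2d}W$ for all $j\le2d$. Now let $f\in\mathcal C$ and $j=|I(f)|$. By continuity and (a),
$$
f(w)=\lim_{i\to\infty}E_if\le E_{i_j(f)}f+W\le2K^{2d}W<1.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lattices}]
For (i), take $Q_0=[0,1/4]^d$ and apply Proposition~\ref{p:cost} with $\eta=1/(4d)$. By Lemma~\ref{l:select}, the set of $w\in Q_0$ at which all functions of $\cF(\Delta,M,\ve)$ are less than $1$ has dimension $d$. For such $w$, the grid $\Delta+w$ misses $\Pi_\tau$ for every $\tau\in\cT$. This follows from Lemma~\ref{l:slab} if $\tau$ is cuspidal, and from $f_\tau(w)<1$ otherwise. Lemma~\ref{l:boxes} now gives the required bound, with a constant depending only on $\cK$.

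For (ii), take $Q_0$ inside the given open set. Apply Proposition~\ref{p:cost} to $\cK=\{\Delta_j\}$ with $\eta=2^{-j}/(4d)$. The union of the resulting families has cost at most $1/(4d)$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:pairs}]
We prove a more general statement. Let $\Theta$ be a real $m\times n$ matrix with $d=m+n\ge3$. Then, for some $c=c(d)>0$, the set of $\gamma\in\RR^m$ such that
\begin{equation}\label{eq:matrix}
h_d(\|q\|)\prod_{j=1}^n\max(1,|q_j|)\prod_{i=1}^m\langle(\Theta q)_i-\gamma_i\rangle\ge c
\qquad\text{for all }q\in\ZZ^n\setminus\{0\}
\end{equation}
has dimension $m$. Theorem~\ref{th:pairs} is the case $m=2$, $n=1$.

We may assume that the entries of $\Theta$ lie in $[0,1]$. The lattices
$$
\Delta_\Theta:=\{(q,\Theta q-p):\ q\in\ZZ^n,\ p\in\ZZ^m\}
$$
then form a compact set. Let $w=(w',-\gamma)\in[0,1]^d$ belong to the set in Theorem~\ref{th:lattices}(i). Given $q\ne0$, let $p$ be a nearest integer vector to $\Theta q-\gamma$. The point $(q+w',\Theta q-p-\gamma)$ of $\Delta_\Theta+w$ has norm at most $2\|q\|$, and $|q_j+w_j'|\le2\max(1,|q_j|)$. This gives \eqref{eq:matrix}. Finally, a subset of $\RR^n\times\RR^m$ of dimension $n+m$ projects onto a subset of $\RR^m$ of dimension $m$.
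\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
Choose $\lambda<\lambda'<d-2$ and use the notation of Section~\ref{sec:compact}. If $w\notin\Omega_n$, then $\Delta+bw$ contains a point $x$ with $\|x\|\le\rho$, for some $b\in B_n$. The point $v=b^{-1}x\in\Delta+w$ satisfies $\|v\|\ll2^n$ and $|N(v)|\le n^{-\lambda'}$. Thus $h(\|v\|)|N(v)|\ll n^{\lambda-\lambda'}$. It follows that
$$
\Bad(\Delta,h)\subset\bigcup_{n_1}\ \bigcap_{n\ge n_1}\Omega_n .
$$

Fix a large $n_1$, and put $L_j:=D\lceil\log_2n_j\rceil$ and $n_{j+1}:=n_j+3L_j$. Then $n_{j+1}-L_{j+1}\ge n_j+L_j$, so Proposition~\ref{p:thin} can be applied at $n_1,n_2,\dots$ in succession. In a dyadic unit cube, the proportion of dyadic cubes of side $2^{-n_j-L_j}$ that meet $\bigcap_{n\ge n_1}\Omega_n$ is therefore at most
$$
\prod_{i\le j}n_i^{-\theta}\le2^{-\theta(L_1+\dots+L_j)/(2D)}\le2^{-\theta(n_j+L_j-n_1)/(6D)} .
$$
Each of these intersections has dimension at most $d-\theta/(6D)$, and so does their union.
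\end{proof}

\end{document}
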